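\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ve}{\varepsilon}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\er}{e_{\mathrm{rel}}}
\newcommand{\io}{\int_\Omega}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Sharp interface limit for all well-prepared data]
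{Sharp interface limit of a tumor-growth model for all energetically well-prepared data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a Cahn--Hilliard equation coupled with a nutrient equation as the interface thickness $\ve$ tends to zero. Fei, Tao and Wang showed that a smooth solution of the sharp interface model is the limit of a specially constructed family of diffuse solutions. We show that it is the limit of every family whose initial data and initial energies converge, in any dimension and on the whole interval of smooth existence. This follows from a stability estimate for a relative energy, which is uniform in $\ve$ and has an additive error of the optimal order $\ve$. The estimate also covers more general reaction terms and the Cahn--Hilliard equation itself. The proof uses neither asymptotic expansions nor a spectral estimate.
\end{abstract}

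\maketitle

\section{Introduction}

This paper concerns the behavior, for small $\ve>0$, of the system
\begin{equation}\label{model}
\left\{
\begin{array}{ll}
u^\ve_t-\Delta(\mu^\ve-\gamma\sigma^\ve)=R(u^\ve,\sigma^\ve,\mu^\ve)\qquad&\text{in }\Omega\times(0,T),\\[3pt]
\sigma^\ve_t-\Delta\sigma^\ve=S(u^\ve,\sigma^\ve,\mu^\ve)&\text{in }\Omega\times(0,T),\\[3pt]
\mu^\ve=-\ve\Delta u^\ve+\ve^{-1}f'(u^\ve)&\text{in }\Omega\times(0,T),\\[3pt]
u^\ve=u_0^\ve,\quad \sigma^\ve=\sigma_0^\ve&\text{on }\Omega\times\{0\},\\[3pt]
\partial_\nn u^\ve=\partial_\nn\mu^\ve=\partial_\nn\sigma^\ve=0&\text{on }\partial\Omega\times(0,T),
\end{array}
\right.
\end{equation}
in a bounded smooth domain $\Omega\subset\mathbb R^N$, $N\geq2$. The unknowns are the tumor phase $u^\ve$, the nutrient $\sigma^\ve$ and the chemical potential $\mu^\ve$. The potential is $f(u)=(u^2-1)^2$, and $\gamma\in\mathbb R$ is a chemotaxis coefficient. Our principal example is the model studied by Rocca and Scala \cite{RS} and by Fei, Tao and Wang \cite{FTW}:
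\begin{equation}\label{example}
\gamma=0,\qquad R=-S=2\sigma+u-\mu .
\end{equation}
All that we need of the reaction terms is the following standing assumption.
\begin{itemize}
\item[(A)] $R,S:\mathbb R^3\to\mathbb R$ are locally Lipschitz and grow at most linearly, and $R$ is nonincreasing in $\mu$.
\end{itemize}
For bounded Lipschitz $P\geq0$, this also allows the laws $R=-S=P(u)(\sigma-\mu)$ and $R=(\sigma-1)P(u)$, $S=-\sigma P(u)$, which come from \cite{HZO} and \cite{GLSS}. The choice $\gamma=0$, $R=S=0$ gives the Cahn--Hilliard equation.

Three kinds of rigorous results are known for such limits. The first goes back to Alikakos, Bates and Chen \cite{ABC} and combines matched expansions with the spectral estimate of \cite{C94}. In this way it is proved in \cite[Theorem 1.1]{FTW} that, given a smooth solution of the limit problem for \eqref{example}, \emph{there exist} initial data for which the diffuse solutions converge to it. The method needs data that agree with an approximate solution up to a power of $\ve$; see also \cite{AM}.

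The second kind uses $\Gamma$-convergence of gradient flows, as in Le \cite{Le} and in \cite{RS}. These results are conditional. They assume that the interface produced by the limit process is smooth, and for the equations considered here they make a further hypothesis on the solutions at positive times.

The third kind, due to Chen \cite{C96}, allows general data and gives subsequences that converge to varifold solutions. It was extended to tumor models by Melchionna and Rocca \cite{MR} and by Riva and Rocca \cite{RR}. It gives no rate and does not identify the limit with the classical solution. Moreover, \cite{RR} leaves chemotaxis open and needs $P(\pm1)=0$ for the second law above.

For the Allen--Cahn equation, Fischer, Laux and Simon \cite{FLS} obtained convergence with rates from a relative energy inequality. As noted in \cite{RR}, this method has not been available for equations of Cahn--Hilliard type. The closest result is the weak-strong uniqueness theorem of Fischer, Hensel, Laux and Simon \cite{FHLS} for the Mullins--Sekerka flow in dimensions two and three. It compares two sharp interfaces and works with integer rectifiable varifolds, which are shown to be graphs at suitable times. Our aim is a relative energy inequality for \eqref{model} itself, in every dimension.

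The limit problem associated with \eqref{model} reads
\begin{equation}\label{sharp}
\left\{
\begin{array}{ll}
-\Delta(\bar\mu-\gamma\bar\sigma)=R(\pm1,\bar\sigma,\bar\mu)\qquad&\text{in }\Omega_\pm(t),\\[3pt]
\bar\sigma_t-\Delta\bar\sigma=S(\pm1,\bar\sigma,\bar\mu)&\text{in }\Omega_\pm(t),\\[3pt]
{[\bar\mu]}=[\bar\sigma]=[\partial_\nn\bar\sigma]=0&\text{on }\Gamma_t,\\[3pt]
{[\partial_\nn\bar\mu]}=-2V,\qquad\bar\mu=c_0\kappa&\text{on }\Gamma_t,\\[3pt]
\partial_\nn\bar\mu=\partial_\nn\bar\sigma=0&\text{on }\partial\Omega .
\end{array}
\right.
\end{equation}
Here $\Gamma_t$ is the common boundary in $\Omega$ of the two phases $\Omega_\pm(t)$. If $d$ is the signed distance to $\Gamma_t$, positive in $\Omega_+(t)$, then $\nn=\nabla d$, $V=-d_t$ and $\kappa=-\Delta d$ on $\Gamma_t$. A bracket denotes the value from $\Omega_+$ minus the value from $\Omega_-$. We put $\bar u=\pm1$ in $\Omega_\pm(t)$ and
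\[
\psi(u)=\int_0^u\sqrt{2f(z)}\,dz,\qquad c_0=\psi(1)=\frac12\int_{-1}^1\sqrt{2f(z)}\,dz .
\]
We call a solution of \eqref{sharp} \emph{smooth} if $(\Gamma_t)_{0\leq t\leq T}$ is a smooth family of nonempty closed hypersurfaces in $\Omega$, not necessarily connected, the phases move with $\Gamma_t$, and $\bar\mu,\bar\sigma$ are smooth up to the boundary in each space-time phase.

By a \emph{solution} of \eqref{model} we mean a triple with
\[
u^\ve\in L^2(0,T;H^2),\qquad \mu^\ve,\sigma^\ve\in L^2(0,T;H^1),\qquad u^\ve_t,\sigma^\ve_t\in L^2(0,T;(H^1)'),
\]
which attains the initial data and satisfies $\partial_\nn u^\ve=0$, the third equation almost everywhere, and the weak form of the first two equations with test functions in $H^1=H^1(\Omega)$. Classical solutions are included; for existence results see \cite{RS,RR}.

We measure the error as follows. Fix $\delta\in(0,1)$ so small that, for all $t\in[0,T]$, the surface $\Gamma_t$ has a smooth tubular neighborhood of radius $3\delta$ inside $\Omega$. Fix an even function $\zeta\in C_c^\infty(-\delta,\delta)$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $[-\frac\delta2,\frac\delta2]$. Set
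\[
\Gamma_t(\delta)=\{|d(\cdot,t)|<\delta\},\quad \rho=\min(|d|,\delta),\quad \eta(r)=(1-r^2)\zeta(r),\quad \xi=\eta(d)\nabla d .
\]
The energy and the relative energy of \cite{FLS} are
\[
E_\ve(u)=\io e_\ve(u),\quad e_\ve(u)=\frac\ve2|\nabla u|^2+\frac{f(u)}\ve,\qquad
\cE^\ve(t)=E_\ve(u^\ve)-\io\xi\cdot\nabla\psi(u^\ve)\geq0 .
\]
Writing $\|\cdot\|$ and $\|\cdot\|_*$ for the norms of $L^2(\Omega)$ and $(H^1)'$, we define
\[
\cH^\ve(t)=\cE^\ve(t)+\|u^\ve-\bar u\|_*^2+\|\sigma^\ve-\bar\sigma\|^2 .
\]

The obstacle to a Gronwall inequality for $\cH^\ve$ is the kink of $\bar\mu$ on $\Gamma_t$. Let $B$ be an extension of $V\nn$, and put $v=u^\ve-\bar u$ and $G=\nabla(\mu^\ve-\bar\mu)+vB$. Comparing $\mu^\ve$ with $\bar\mu$ produces the terms
\[
-\|G\|^2+\io vB\cdot G .
\]
Since $\|v\|^2$ can be as large as $(\cH^\ve)^{1/2}$, Young's inequality gives only $\frac{d}{dt}\cH^\ve\lesssim(\cH^\ve)^{1/2}$, which does not propagate smallness. The kink must therefore be moved to the transition layer of $u^\ve$, although this layer need not be a graph and may have many components.

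We do this by replacing $\bar\mu$ with $\bar\mu-V(|\tilde d|-|d|)$ near $\Gamma_t$. In normal coordinates $(y,r)$, the function $\tilde d$ is given by
\begin{equation}\label{idea}
\tilde d(y,r,t)=\int_0^\infty\Theta\Big(\frac{r-H(y,\tau,t)}{\tau}\Big)d\tau .
\end{equation}
Here $\Theta$ is a fixed odd function, and $H$ is obtained by running the heat flow in $y$, for the time $\tau+\ve$, on the mean height $h$ of the layer. The relative energy controls $\nabla h$ in $L^1+L^2$, and the dissipation controls $h_t$ in $H^{-1}$. Because of the parabolic scaling between $\tau$ and $y$, these two bounds control all first derivatives of $\tilde d-d$ in $L^2$.

Several ingredients are borrowed. The treatment of the stress tensor follows \cite{FLS}, the negative norm is used as in \cite{ABC,FTW}, and the mean of the chemical potential is estimated by an inner variation as in \cite{C96}. Fischer and Hensel \cite{FH} introduced the weighted bulk error and used mollified heights along normal lines to compensate a kink in a fluid velocity; heights of diffuse interfaces appear in \cite{AFM}. The idea of adapting the comparison potential to the perturbed interface is in \cite{FHLS}. The new ingredient is \eqref{idea}, together with its estimates, which require no regularity of the layer.

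We now state the results.

\begin{Theorem}\label{main}
Let $N\geq2$, assume {\rm(A)}, and let $(\bar\mu,\bar\sigma,\Gamma)$ be a smooth solution of \eqref{sharp} on $[0,T]$. There are constants $c,C>0$ such that, for every $\ve>0$, every solution of \eqref{model} with $\cH^\ve(0)+\ve\leq c$ satisfies
\begin{equation}\label{mainest}
\sup_{0\leq t\leq T}\Big(\cH^\ve(t)+\io\rho\,|u^\ve-\bar u|\Big)
+\int_0^T\Big(\|\mu^\ve-\bar\mu\|^2+\|\nabla(\sigma^\ve-\bar\sigma)\|^2\Big)dt
\leq C\big(\cH^\ve(0)+\ve\big).
\end{equation}
\end{Theorem}

\begin{Corollary}\label{cor1}
In the setting of Theorem \ref{main}, take any family of solutions of \eqref{model} such that, as $\ve\to0$,
\begin{equation}\label{wp}
u_0^\ve\to\bar u(0)\ \text{in }L^1(\Omega),\qquad
\sigma_0^\ve\to\bar\sigma(0)\ \text{in }L^2(\Omega),\qquad
E_\ve(u_0^\ve)\to2c_0|\Gamma_0| .
\end{equation}
Then $a_\ve:=\cH^\ve(0)+\ve\to0$. For small $\ve$, all $t\in[0,T]$ and all $\phi\in C^1(\overline\Omega)$,
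\begin{align}
&\|(u^\ve-\bar u)(t)\|_{L^1(\Omega)}+\|(\sigma^\ve-\bar\sigma)(t)\|+\|\mu^\ve-\bar\mu\|_{L^2(\Omega\times(0,T))}\leq Ca_\ve^{1/2},\label{c1}\\
&\|(u^\ve-\bar u)(t)\|_{L^1(\Omega\setminus\Gamma_t(\delta))}\leq Ca_\ve,\qquad
\|\nabla(\mu^\ve-\bar\mu)\|_{L^2(\Omega\times(0,T))}\leq Ca_\ve^{1/4},\label{c2}\\
&\Big|\io\phi\,e_\ve(u^\ve(t))-2c_0\int_{\Gamma_t}\phi\,\Big|\leq Ca_\ve^{1/2}\|\phi\|_{C^1}.\label{c3}
\end{align}
\end{Corollary}

Thus the whole family converges to the classical solution, and the limit interface has multiplicity one at every time. No rate, profile or topology is imposed on the data. Condition \eqref{wp} is also necessary for this convergence, since it is contained in \eqref{c1} and \eqref{c3} at $t=0$.

\begin{Corollary}\label{cor2}
{\rm(1)} For $u_0^\ve=\tanh(\sqrt2\,d(\cdot,0)/\ve)$ and $\sigma_0^\ve=\bar\sigma(0)$ one has $\cH^\ve(0)\leq C\ve^2$. Hence $\sup_t\cH^\ve(t)\leq C\ve$ for small $\ve$.

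{\rm(2)} Every family satisfying \eqref{wp} has $\liminf_{\ve\to0}\ve^{-1}\int_0^T\cE^\ve dt>0$.

In particular, the term $\ve$ in \eqref{mainest} cannot be replaced by $o(\ve)$.
\end{Corollary}

\begin{Remark}
For its special data, \cite{FTW} compares $u^\ve$ with an approximate solution in uniform norms, and we do not reprove that estimate. It cannot hold in the class \eqref{wp}: adding a bump of height one on a ball of radius $\ve$ costs only $O(\ve^{N-1})$ in energy. Corollary \ref{cor2} asserts optimality for the relative energy. We do not claim that the resulting $L^1$ rate $\ve^{1/2}$ is optimal for the data in (1).
\end{Remark}

\begin{Remark}
The arXiv version of \cite{FTW} states the Gibbs--Thomson law with $2c_0$ in place of $c_0$. The solvability condition from which it is derived there gives $c_0$, because the derivative of the transition profile has integral $2$.
\end{Remark}

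Section 2 collects the estimates that follow directly from the relative energy. In Section 3 we prove two coercivity inequalities, and deduce Theorem \ref{main} and its corollaries from the properties of $\tilde d$. These properties are established in Section 4. The Appendix justifies two standard tools.

The constants $C$, and those implied by $O(\cdot)$, depend only on $\Omega,T,\gamma,R,S,\delta,\zeta$ and the solution of \eqref{sharp}. Any further dependence is shown by a subscript.

\section{Relative energy near the interface}

From now on $\ve\leq1$, and we drop the superscript $\ve$. Put
\[
v=u-\bar u,\qquad w=\mu-\bar\mu,\qquad s=\sigma-\bar\sigma,\qquad M=\cH+\ve,\qquad\beta=\sqrt{\ve M},
\]
so that $\ve\leq\beta\leq M$. The function $E_\ve(u(t))$ is absolutely continuous on $[0,T]$, with
\begin{equation}\label{chain}
\frac d{dt}E_\ve(u)=\langle u_t,\mu\rangle,
\end{equation}
and $M$ is continuous; see the Appendix. In particular $u(t)\in H^1\cap L^4$ for every $t$. Statements involving $\mu$, $\nabla\sigma$ or a time derivative are meant for almost every $t$.

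\subsection{Coordinates in $\Gamma_t(\delta)$}

Let $\Sigma=\Gamma_0$, and let $X_t:\Sigma\to\Gamma_t$ be the flow of $V\nn$. We use the coordinates
\[
x=X(y,r,t)=X_t(y)+r\,\nn(X_t(y),t),\qquad y\in\Sigma,\quad |r|\leq2\delta .
\]
Then $r=d$, $\partial_r=\nabla d\cdot\nabla$, and $dx=J\,dy\,dr$ with $J$ smooth and positive. Integrals in $r$ are over $(-\delta,\delta)$ unless stated otherwise, and $|\cdot|_p$ is the norm of $L^p(\Sigma)$.

Let $B$ be a smooth vector field, compactly supported in $\Omega$, which equals $\partial_tX\circ X^{-1}$ for $|d|\leq2\delta$. There $D_t=\partial_t+B\cdot\nabla$ is the time derivative at fixed $(y,r)$, so $D_td=0$ and $D_tJ=J\dv B$. Also $B=V\nn$ on $\Gamma_t$. Taking the gradient of $D_t\int_0^d\eta(r)dr=0$ and using $D_t|\xi|^2=0$, we obtain
\begin{equation}\label{xi}
D_t\xi_j+\xi_i\partial_jB_i=0,\qquad \xi_i\xi_j\partial_jB_i=0\qquad\text{in }\Omega,
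\end{equation}
with summation over repeated indices. We shall also use
\begin{equation}\label{gauss}
\rho^2\leq1-|\xi|\leq C\rho^2,\qquad \io\bar u\dv Y=-2\int_{\Gamma_t}Y\cdot\nn\quad\text{for }Y\in H_0^1(\Omega;\mathbb R^N).
\end{equation}

Let $\cP_\tau=e^{\tau\Delta_\Sigma}$ be the heat semigroup of $\Sigma$. For $0<\tau\leq2$, $p=1,2$ and $j=0,1$, it satisfies (see the Appendix)
\begin{align}
&|\cP_\tau\phi|_p\leq|\phi|_p,\qquad|\cP_\tau\dv_\Sigma Y|_p\leq C\tau^{-1/2}|Y|_p,\label{P1}\\
&\tau\|\cP_\tau\phi\|_{H^j(\Sigma)}^2+\int_0^2\|\cP_{\tau'}\phi\|^2_{H^j(\Sigma)}d\tau'\leq C\|\phi\|^2_{H^{j-1}(\Sigma)},\label{P2}\\
&\Big|\sup_{\tau'>0}|\cP_{\tau'}\phi|\Big|_2\leq C|\phi|_2 .\label{P3}
\end{align}

\subsection{Equations for the errors}

For $\phi\in H^1$ we have
\begin{equation}\label{ubar}
\langle\bar u_t,\phi\rangle=-2\int_{\Gamma_t}V\phi=\io\bar u\dv(\phi B).
\end{equation}
Integrating by parts in \eqref{sharp}, we see that $(\bar u,\bar\sigma,\bar\mu)$ satisfies the weak form of the first two equations of \eqref{model}. Hence
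\begin{equation}\label{erreq}
\langle v_t,\phi\rangle=-\io\nabla(w-\gamma s)\cdot\nabla\phi+\io\hat R\phi,\qquad
\langle s_t,\phi\rangle=-\io\nabla s\cdot\nabla\phi+\io\hat S\phi,
\end{equation}
where $\hat R=R(u,\sigma,\mu)-R(\bar u,\bar\sigma,\bar\mu)$ and $\hat S$ is defined in the same way. Since $(\bar u,\bar\sigma,\bar\mu)$ is bounded, (A) gives
\begin{equation}\label{react}
|\hat R|+|\hat S|\leq C(|v|+|s|+|w|),\qquad \hat Rw\leq C(|v|+|s|)|w| .
\end{equation}
For the second inequality, add and subtract $R(u,\sigma,\bar\mu)$.

Define
\[
\dot u=u_t+B\cdot\nabla u,\qquad G=\nabla w+vB .
\]
By \eqref{ubar}, $\langle\dot u,\phi\rangle=\langle v_t,\phi\rangle-\io v\dv(\phi B)$. Therefore
\begin{equation}\label{udot}
\langle\dot u,\phi\rangle=-\io(G-\gamma\nabla s)\cdot\nabla\phi+\io(\hat R-v\dv B)\phi .
\end{equation}
For smooth $\phi$, and by density for all $\phi\in H^1(\Omega\times(0,T))$, the function $\io u\phi$ is absolutely continuous and
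\begin{equation}\label{product}
\frac d{dt}\io u\phi=\langle\dot u,\phi\rangle+\io u\,(D_t\phi+\phi\dv B).
\end{equation}
The same formula holds with $\bar u$ or $1$ in place of $u$, without the first term on the right.

\subsection{Estimates in $\Omega$}

Put $\ba=\sqrt\ve\,\nabla u$ and $b=\sqrt{2f(u)/\ve}$. Then $\nabla\psi(u)=b\ba$, and $\cE$ is the integral of
\begin{equation}\label{erel}
\er=e_\ve(u)-\xi\cdot\nabla\psi(u)=\tfrac12|\ba-b\xi|^2+\tfrac12(1-|\xi|^2)b^2 .
\end{equation}
We introduce the truncation $\chi=\max(-1,\min(1,2u))$. Since $\nabla\chi=0$ where $|u|\geq\frac12$, and $b(|\ba|-\xi\cdot\ba)\leq\er$, we have
\begin{equation}\label{chi}
|u-\chi|+|u-\chi|^2\leq C|u^2-1|,\qquad
\rho^2|\nabla\chi|\leq|\nabla\chi|-\xi\cdot\nabla\chi\leq C\er .
\end{equation}
For $y\in\Sigma$ let
\[
k(y)=\int|u^2-1|\,dr,\qquad\ell(y)=\int|v|\,dr,\qquad\omega(y)=\int(|\nabla\chi|-\xi\cdot\nabla\chi)\,dr .
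\]

\begin{Lemma}\label{basic}
If $M\leq1$, then $E_\ve(u)+\|u\|\leq C$, $|\omega|_1\leq CM$, and
\[
\io|u^2-1|+|k|_2+\io|\psi(u)-c_0u|\leq C\beta .
\]
\end{Lemma}

\begin{proof}
As $\psi$ has cubic growth,
\[
E_\ve(u)=\cE-\io\psi(u)\dv\xi\leq C+\frac12\io f(u)\leq C+\frac12E_\ve(u).
\]
This bounds $E_\ve(u)$ and $\|u\|$. The bound for $\omega$ follows from \eqref{chi}.

Next, $b-\xi\cdot\ba=(1-|\xi|^2)b-\xi\cdot(\ba-b\xi)$, so $\|b-\xi\cdot\ba\|\leq C\sqrt M$ by \eqref{erel}. Consider the identity
\[
\sqrt2\,|u^2-1|=\sqrt\ve\,(b-\xi\cdot\ba)+\ve\,\xi\cdot\nabla u .
\]
Integrating over $\Omega$, and by parts in the last term, gives $\io|u^2-1|\leq C(\beta+\ve)\leq C\beta$. Integrating only in $r$ turns the last term into $-\ve\int\eta'u\,dr$, and gives $|k|_2\leq C\beta$.

Finally, $\psi(u)-c_0u$ vanishes at $u=\pm1$, so $|\psi(u)-c_0u|\leq C(|u^2-1|+f(u))$. Since $\io f(u)\leq C\ve$, the last estimate follows.
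\end{proof}

\begin{Lemma}\label{stress}
Let $Y=B$ or $Y=\xi$, and define $W[Y]_j=\xi_j\dv Y-\xi_i(\partial_iY_j+\partial_jY_i)$. If $M\leq1$, then
\[
\io\mu\,Y\cdot\nabla u=c_0\io u\dv W[Y]-\io b^2\xi_i\xi_j\partial_jY_i+O(M).
\]
\end{Lemma}

\begin{proof}
The tensor $\mathbb T=e_\ve(u)I-\ba\otimes\ba$ satisfies $\dv\mathbb T=\mu\nabla u$. Thus the left-hand side equals $-\io\mathbb T:\nabla Y$. With $\mathbf p=\ba-b\xi$ and $\psi=\psi(u)$,
\[
\mathbb T=(\er I-\mathbf p\otimes\mathbf p)+\big((\xi\cdot\nabla\psi)I-\xi\otimes\nabla\psi-\nabla\psi\otimes\xi\big)+b^2\xi\otimes\xi .
\]
The first bracket is $O(\er)$. The product of the second with $\nabla Y$ is $W[Y]\cdot\nabla\psi$. We integrate this term by parts and replace $\psi(u)$ by $c_0u$, using Lemma \ref{basic}.
\end{proof}

\subsection{The height of the transition layer}

Define
\[
h(y,t)=-\frac12\int\zeta(r)\,u\,dr,\qquad h_0(y,t)=-\frac12\int\zeta(r)\,\chi\,dr .
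\]
We shall differentiate $h$ in time and $h_0$ in space. Since $\zeta$ is even, $\int\zeta\bar u\,dr=0$. Together with \eqref{chi} this gives
\begin{equation}\label{hh}
|h|\leq\ell,\qquad|h_0|\leq1,\qquad|h-h_0|\leq Ck .
\end{equation}

\begin{Lemma}\label{height}
{\rm(1)} We have $h\in H^1(0,T;H^{-1}(\Sigma))$ and
\[
\|h_t\|_{H^{-1}(\Sigma)}\leq C\|\dot u\|_*,\qquad\|h_0\|_{H^{-1}(\Sigma)}\leq C\|\chi-\bar u\|_* .
\]

{\rm(2)} If $M\leq1$, then $\nabla_\Sigma h_0=Y_1+Y_2$ with $|Y_1|_1+|Y_2|_2^2\leq CM$.

{\rm(3)} For almost every $y$ with $\omega(y)<1$ there is $r_0\in[-\delta,\delta]$ such that
\[
\int\big(|u-\sgn(r-r_0)|+|u-\sgn(r-r_0)|^2\big)dr\leq Ck,\qquad r_0^2+|r_0-h|\leq C(h^2+k).
\]
\end{Lemma}

\begin{proof}
(1) For $\phi\in H^1(\Sigma)$ let $\phi^\sharp=-\zeta(r)\phi(y)/(2J)$, extended by zero. Then $\|\phi^\sharp\|_{H^1}\leq C\|\phi\|_{H^1(\Sigma)}$ and
\[
\int_\Sigma h\phi=\io u\phi^\sharp,\qquad\int_\Sigma h_0\phi=\io(\chi-\bar u)\phi^\sharp,\qquad D_t\phi^\sharp+\phi^\sharp\dv B=0 .
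\]
By \eqref{product}, $\frac d{dt}\int_\Sigma h\phi=\langle\dot u,\phi^\sharp\rangle$. Both claims follow.

(2) The component $\nabla^\top\chi$ of $\nabla\chi$ orthogonal to $\nabla d$ satisfies
\[
|\nabla^\top\chi|^2\leq|\nabla\chi|^2-(\xi\cdot\nabla\chi)^2\leq2|\nabla\chi|\,(|\nabla\chi|-\xi\cdot\nabla\chi).
\]
Moreover $\int|\nabla\chi|\,dr=\omega-\int\eta'\chi\,dr\leq\omega+C$. Hence
\[
|\nabla_\Sigma h_0|\leq C\int|\nabla^\top\chi|\,dr\leq C\sqrt{\omega(1+\omega)} .
\]
Take $Y_1=1_{\{\omega\geq1\}}\nabla_\Sigma h_0$ and $Y_2=1_{\{\omega<1\}}\nabla_\Sigma h_0$. Then $|Y_1|+|Y_2|^2\leq C\omega$, and Lemma \ref{basic} applies.

(3) For almost every $y$, the function $u(y,\cdot)$ is absolutely continuous. The negative part of $\partial_r\chi$ is at most $|\nabla\chi|-\eta\,\partial_r\chi$. So if $\omega(y)<1$, then $\chi$ cannot pass from $1$ to $-1$ as $r$ increases. Let $r_0$ be the supremum of $\{r\in(-\delta,\delta):\chi=-1\}\cup\{-\delta\}$. Then $u>-\frac12$ for $r>r_0$, and $u<\frac12$ for $r<r_0$. Therefore the integrand in the first claim is at most $5|u^2-1|$.

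Let $Z=-\frac12\int\zeta(r)\sgn(r-r_0)\,dr=\int_0^{r_0}\zeta\,dr$. The first claim gives $|h-Z|\leq Ck$. The choice of $\zeta$ gives $|r_0|\leq2|Z|$ and $|Z-r_0|\leq Cr_0^2$. Thus $r_0^2\leq(2|h|+Ck)|r_0|$, which implies $r_0^2\leq C(h^2+k)$. The bound for $|r_0-h|$ follows.
\end{proof}

\section{Coercivity and error estimates}

We first bound the bulk error and the error in the chemical potential. We then state the properties of $\tilde d$, whose proof is postponed to Section 4, and prove the main results.

\subsection{Coercivity}

Let
\[
L=\io\rho|v|+|\ell|_2^2 .
\]
The following interpolation inequality shows that $L$ is of lower order than the relative energy.

\begin{Lemma}\label{interp}
If $M\leq1$, then $L\leq\alpha M+C_\alpha(\|v\|_*^2+\ve)$ for every $\alpha\in(0,1)$. In particular $L\leq CM$.
\end{Lemma}

\begin{proof}
Put $v_0=\chi-\bar u$ and $L_0=\io\rho|v_0|$. Since $|v_0|\leq2$, we have $\int|v_0|dr\leq4z+z^{-1}\int|r||v_0|dr$ for all $z>0$. Hence $(\int|v_0|dr)^2\leq16\int|r||v_0|dr$. By \eqref{chi} and Lemma \ref{basic},
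\begin{equation}\label{LL0}
L\leq C(L_0+\beta),\qquad\|v_0\|_*^2\leq2\|v\|_*^2+C\beta .
\end{equation}
Fix $\lambda\in(0,\delta)$. We estimate $L_0$ in three steps.

\underline{Step 1.} \emph{The height.} By Lemma \ref{height}(2),
\[
h_0=\cP_{\lambda^2}h_0-\int_0^{\lambda^2}\cP_\tau\dv_\Sigma(Y_1+Y_2)\,d\tau .
\]
Multiply by $h_0$ and integrate. Using $|h_0|\leq1$, \eqref{P1}, \eqref{P2} and Lemma \ref{height}(1), we get
\[
|h_0|_2^2\leq C\lambda^{-1}|h_0|_2\|v_0\|_*+C\lambda\big(M+|h_0|_2\sqrt M\big).
\]
Thus $|h_0|_2^2\leq C\lambda M+C_\lambda\|v_0\|_*^2$. By \eqref{hh} and \eqref{LL0},
\[
|h|_2^2\leq C\lambda M+C_\lambda(\|v\|_*^2+\beta).
\]

\underline{Step 2.} \emph{The region $|d|<\lambda$.} If $\omega(y)\geq1$, then $\int_{-\lambda}^\lambda|r||v_0|dr\leq2\lambda^2\omega$. If $\omega(y)<1$, then Lemma \ref{height}(3) and \eqref{chi} give
\[
\int|r||v_0|\,dr\leq r_0^2+Ck\leq C(h^2+k).
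\]
Integrating in $y$ and using Step 1, we find
\[
\int_{\{|d|<\lambda\}}\rho|v_0|\leq C\lambda M+C_\lambda(\|v\|_*^2+\beta).
\]

\underline{Step 3.} \emph{The region $|d|\geq\lambda$.} Let $\nu$ be the measure of $\{|d|\geq\lambda,\ |v_0|=2\}$. We have $|v_0|\in\{0,2\}$ outside the set $\{|u|<\frac12\}$, whose measure is at most $C\beta$. Hence
\[
\int_{\{|d|\geq\lambda\}}\rho|v_0|\leq2\nu+C\beta .
\]
Let $\varphi\geq0$ be a smooth function of $|d|$, equal to $0$ for $|d|\leq\lambda/2$ and to $1$ for $|d|\geq\lambda$. Then $\varphi|v_0|=-\varphi\bar uv_0$ and $\|\varphi\bar u\|_{H^1}\leq C_\lambda$, so
\[
\nu\leq C_\lambda\|v_0\|_* .
\]
On the other hand, $|\varphi v_0|+|\nabla(\varphi v_0)|\leq C_\lambda(\rho|v_0|+\rho^2|\nabla\chi|)$. The embedding $W^{1,1}\subset L^{N/(N-1)}$ and \eqref{chi} therefore give
\[
\nu^{(N-1)/N}\leq C_\lambda(L_0+M).
\]
For every $\alpha'>0$ we have $\nu\leq\alpha'\nu^{(N-1)/N}+C_{\alpha'}\nu^2$. Choosing $\alpha'$ in terms of $\lambda$, we obtain $\nu\leq\lambda(L_0+M)+C_\lambda\|v_0\|_*^2$.

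Steps 2 and 3 show that
\[
L_0\leq C\lambda(L_0+M)+C_\lambda(\|v\|_*^2+\beta).
\]
Take $\lambda$ small in terms of $\alpha$ and absorb $L_0$. Then use \eqref{LL0}, and apply Young's inequality to $\beta=\sqrt{\ve M}$.
\end{proof}

For $\phi\in H^1$ define
\[
\tn{\phi}=\|\phi\|+\Big|\sup_{|r|<\delta}|\phi(\cdot,r)|\Big|_2 .
\]
The fundamental theorem of calculus on normal lines gives
\begin{equation}\label{trace}
\tn{\phi}\leq C\|\phi\|+C\Big|\int|\partial_r\phi|\,dr\Big|_2\leq C\|\phi\|_{H^1}.
\end{equation}
If $M\leq1$, then
\begin{equation}\label{vphi}
\io\rho v^2\leq CM,\qquad\io|v||\phi|\leq C\sqrt M\,\tn{\phi},\qquad\io(|v|+v^2)\leq C\sqrt M .
\end{equation}
Indeed, $v^2=u^2-1-2\bar uv\leq|u^2-1|+2|v|$, so the first bound follows from Lemmas \ref{basic} and \ref{interp}. For the second, use $|\ell|_2\leq C\sqrt M$ in $\Gamma_t(\delta)$ and the first bound outside. The third follows by taking $\phi=1$ and using the inequality for $v^2$ again.

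\begin{Lemma}\label{potential}
There is $M_1\in(0,1]$, independent of $\ve$, such that $M\leq M_1$ implies
\[
\tn{w}\leq C(\|G\|+\sqrt M).
\]
\end{Lemma}

\begin{proof}
\underline{Step 1.} Write $w=w_\Omega+w'$, where $w_\Omega$ is the mean of $w$. Let $\phi$ be the solution with mean zero of $-\Delta\phi=w'$, $\partial_\nn\phi=0$. Then $\|\phi\|_{H^2}\leq C\|w'\|$. Applying \eqref{trace} and \eqref{vphi} to the components of $\nabla\phi$, we get
\[
\|w'\|^2=\io(G-vB)\cdot\nabla\phi\leq C(\|G\|+\sqrt M)\|w'\| .
\]
Since $|\partial_rw'|\leq|G|+C|v|$, the first inequality in \eqref{trace} yields
\begin{equation}\label{wprime}
\tn{w'}\leq C(\|w'\|+\|G\|+|\ell|_2)\leq C(\|G\|+\sqrt M).
\end{equation}

\underline{Step 2.} We apply Lemma \ref{stress} with $Y=\xi$. Here $\xi_i\xi_j\partial_j\xi_i=(\eta^2\eta')(d)=O(\rho)$, and
\[
\io\rho b^2\leq\|\rho b\|\,\|b\|\leq C\sqrt M .
\]
On $\Gamma_t$ we have $c_0W[\xi]\cdot\nn=c_0\Delta d=-\bar\mu$. By \eqref{gauss} and \eqref{vphi},
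\[
\io\mu\,\xi\cdot\nabla u=2\int_{\Gamma_t}\bar\mu+O(\sqrt M).
\]
An integration by parts shows that the left-hand side also equals $2\int_{\Gamma_t}\mu-\io v\dv(\mu\xi)$. Consequently
\[
2\int_{\Gamma_t}w=\io v\big(\dv(\bar\mu\xi)+\xi\cdot(G-vB)+w\dv\xi\big)+O(\sqrt M).
\]
By \eqref{vphi}, the right-hand side is bounded in absolute value by $C(\|G\|+\sqrt M+\sqrt M\,\tn{w})$. The area of $\Gamma_t$ is bounded below, so \eqref{wprime} gives
\[
|w_\Omega|\leq C(\|G\|+\sqrt M)+C\sqrt M\,|w_\Omega| .
\]
The last term is absorbed if $M_1$ is small.
\end{proof}

\subsection{Error estimates}

The next proposition is proved in Section 4. We use the convention $\sgn0=1$.

\begin{Proposition}\label{dist}
There is a continuous function $\tilde d\in H^1(\Sigma\times(-\delta,\delta)\times(0,T))$, defined for $0\leq t\leq T$, with the following properties. Put $\tilde u=\sgn\tilde d$ and $h^*(y,t)=\sup_{|r|<\delta}|\tilde d-d|$. If $M\leq1$, then
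\begin{align}
&|h^*|_2^2\leq CL,\label{d1}\\
&\int_{\Gamma_t(\delta)}\big(|\nabla(\tilde d-d)|^2+|u-\tilde u|^2\big)\leq CM,\label{d2}\\
&\int_{\Gamma_t(\delta)}|D_t\tilde d|^2\leq C\|\dot u\|_*^2 .\label{d3}
\end{align}
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{main}]
We work on an interval $[0,T_*]$ on which $M\leq M_1$. Put
\[
\cD=\|G\|+\|\nabla s\|+\sqrt M .
\]
Lemma \ref{potential}, together with \eqref{react}, \eqref{udot}, \eqref{trace} and \eqref{vphi}, gives
\begin{equation}\label{Dbound}
\tn{w}+\tn{s}+\|\dot u\|_*\leq C\cD .
\end{equation}
We shall compute the derivatives of three functionals and then combine them.

\underline{Step 1.} \emph{The energy.} Let $m=-c_0\dv\xi$ and
\[
\cF_1=E_\ve(u)-\io mu=\cE+\io(c_0u-\psi(u))\dv\xi .
\]
By \eqref{chain} and \eqref{product},
\[
\cF_1'=\langle\dot u,\mu-m\rangle-\io\mu\,B\cdot\nabla u-\io u\,(D_tm+m\dv B).
\]
The first identity in \eqref{xi} shows that $W[B]=D_t\xi-(\xi\cdot\nabla)B+\xi\dv B$. Taking the divergence, we find
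\[
c_0\dv W[B]=c_0(D_t\dv\xi+\dv\xi\,\dv B)=-(D_tm+m\dv B).
\]
By Lemma \ref{stress} and the second identity in \eqref{xi}, the two integrals in $\cF_1'$ cancel up to $O(M)$. Together with Lemma \ref{basic}, this gives
\begin{equation}\label{F1}
|\cF_1-\cE|\leq C\beta,\qquad\cF_1'=\langle\dot u,\mu-m\rangle+O(M).
\end{equation}

\underline{Step 2.} \emph{The limit potential.} The function $g=\bar\mu-m$ is smooth up to the boundary in each phase, and it vanishes on $\Gamma_t$ by the Gibbs--Thomson law. Since $D_t$ is tangent to the space-time interface, $D_tg$ also vanishes there from both sides. Thus $|g|+|D_tg|\leq C\rho$. For $\cF_2=\io vg$, formula \eqref{product} and Lemma \ref{interp} give
\begin{equation}\label{F2}
|\cF_2|\leq CL,\qquad\cF_2'=\langle\dot u,\bar\mu-m\rangle+O(M).
\end{equation}

\underline{Step 3.} \emph{Moving the kink.} Let $A=\zeta(d)\,d_t$; products with $A$ or its derivatives are extended by zero outside $\Gamma_t(\delta)$. Define
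\[
\Phi=A(|\tilde d|-|d|),\qquad Q=u(|\tilde d|-|d|)-(\tilde d-d),\qquad
\cF_3=\io AQ=\io u\Phi-\io A(\tilde d-d).
\]
We can write $Q=v(|\tilde d|-|d|)+(\bar u-\tilde u)|\tilde d|$. Where $\bar u\neq\tilde u$, we have $|d|+|\tilde d|=|d-\tilde d|\leq h^*$. Hence $\int|Q|\,dr\leq\ell h^*+4(h^*)^2$, and \eqref{d1} gives $\int_{\Gamma_t(\delta)}|Q|\leq CL$.

Since $D_td=0$ and $D_t|\tilde d|=\tilde uD_t\tilde d$ almost everywhere, \eqref{product} yields
\[
\cF_3'=\langle\dot u,\Phi\rangle+\io(D_tA+A\dv B)Q+\io A\,(u\tilde u-1)D_t\tilde d .
\]
As $|u\tilde u-1|=|u-\tilde u|$, the last integral is $O(\sqrt M\,\cD)$ by \eqref{d2}, \eqref{d3} and \eqref{Dbound}. Therefore
\begin{equation}\label{F3}
|\cF_3|\leq CL,\qquad\cF_3'=\langle\dot u,\Phi\rangle+O(\sqrt M\,\cD).
\end{equation}

The reason for this choice of $\Phi$ is the identity
\[
\nabla\Phi+vB=(|\tilde d|-|d|)\nabla A+A\tilde u\,\nabla(\tilde d-d)+A(\tilde u-u)\nabla d+v(B+A\nabla d).
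\]
The smooth field $B+A\nabla d$ vanishes on $\Gamma_t$, so it is $O(\rho)$. From \eqref{d1}, \eqref{d2} and \eqref{vphi} we conclude that
\begin{equation}\label{Phi}
\|\nabla\Phi+vB\|+\tn{\Phi}\leq C\sqrt M .
\end{equation}

\underline{Step 4.} \emph{The dissipation.} Let $\cF=\cF_1-\cF_2-\cF_3$. By \eqref{F1}--\eqref{F3},
\[
\cF'=\langle\dot u,w-\Phi\rangle+O(\sqrt M\,\cD).
\]
Since $\nabla(w-\Phi)=G-(\nabla\Phi+vB)$, formula \eqref{udot} gives
\[
\langle\dot u,w-\Phi\rangle=-\io(G-\gamma\nabla s)\cdot\big(G-(\nabla\Phi+vB)\big)+\io(\hat R-v\dv B)(w-\Phi).
\]
By \eqref{react}, the last integral is at most
\[
C\io(|v|+|s|)(|w|+|\Phi|)+C\io|w||\Phi|\leq C\sqrt M\,\cD,
\]
where we used \eqref{vphi}, \eqref{Dbound} and \eqref{Phi}. Using \eqref{Phi} in the first integral too, we obtain
\begin{equation}\label{Fprime}
\cF'\leq-\|G\|^2+|\gamma|\,\|G\|\,\|\nabla s\|+C\sqrt M\,\cD .
\end{equation}

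\underline{Step 5.} \emph{The lower order terms.} Let $\phi\in H^1$ solve $\phi-\Delta\phi=v$, $\partial_\nn\phi=0$. Then $\|\phi\|_{H^1}=\|v\|_*\leq\sqrt M$. Test the two equations in \eqref{erreq} with $\phi$ and $s$, respectively. By \eqref{react}, \eqref{vphi} and \eqref{Dbound},
\begin{align}
\frac12\frac d{dt}\|v\|_*^2&=-\io(w-\gamma s)(v-\phi)+\io\hat R\phi\leq C\sqrt M\,\cD,\label{low1}\\
\frac12\frac d{dt}\|s\|^2+\|\nabla s\|^2&=\io\hat Ss\leq C\sqrt M\,\cD .\label{low2}
\end{align}

\underline{Step 6.} \emph{Conclusion.} By \eqref{F1}--\eqref{F3} and Lemma \ref{interp}, there is $C_1$ such that
\[
|\cF-\cE|\leq C(L+\beta)\leq\tfrac12M+C_1(\|v\|_*^2+\ve).
\]
Set $K=1+C_1+\gamma^2$ and $\cG=\cF+K(\|v\|_*^2+\|s\|^2+\ve)$. Then $\cG$ is absolutely continuous, and $\frac12M\leq\cG\leq CM$. Combining \eqref{Fprime}--\eqref{low2} with Young's inequality, we get
\[
\cG'+\tfrac14\big(\|G\|^2+\|\nabla s\|^2\big)\leq CM\leq C\cG .
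\]
Gronwall's inequality now gives
\begin{equation}\label{final}
\sup_{[0,T_*]}M+\int_0^{T_*}\big(\|G\|^2+\|\nabla s\|^2\big)dt\leq C_2M(0),
\end{equation}
with $C_2\geq1$ independent of $T_*\leq T$. Take $c=M_1/(2C_2)$. If $M(0)\leq c$, then $M\leq M_1$ on $[0,T_*]$ implies $M\leq M_1/2$ there. As $M$ is continuous, \eqref{final} holds with $T_*=T$. The remaining terms in \eqref{mainest} are bounded by Lemmas \ref{interp} and \ref{potential}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
For $\phi\in C^1(\overline\Omega)$, \eqref{erel} and \eqref{gauss} give
\begin{equation}\label{measure}
\io\phi\,e_\ve(u)-2c_0\int_{\Gamma_t}\phi=\io\phi\,\er-\io(\psi(u)-c_0\bar u)\dv(\phi\xi).
\end{equation}
Assume \eqref{wp}. Then $\io f(u_0)\leq C\ve$, so $u_0^2-1$ and $\psi(u_0)-c_0u_0$ tend to zero in $L^1$. Taking $\phi=1$ and $t=0$ in \eqref{measure}, we get $\cE(0)\to0$. Since $v^2\leq|u^2-1|+2|v|$, we also have $\|v(0)\|_*\leq\|v(0)\|\to0$. Thus $a_\ve\to0$.

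Estimate \eqref{c1} and the first part of \eqref{c2} follow from \eqref{mainest} and \eqref{vphi}. The second part of \eqref{c2} follows from \eqref{final}, because
\[
\|\nabla w\|^2\leq2\|G\|^2+C\|v\|^2\leq2\|G\|^2+C\sqrt M .
\]
Finally, \eqref{c3} follows from \eqref{measure}, Lemma \ref{basic} and \eqref{vphi}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
(1) The profile $\theta(z)=\tanh(\sqrt2z)$ satisfies $\theta'=\sqrt{2f(\theta)}$, and $|\nabla d|=1$ almost everywhere. At $t=0$ we therefore have
\[
\er=\ve^{-1}\theta'(d/\ve)^2(1-|\xi|)\leq C\ve^{-1}\theta'(d/\ve)^2\rho^2,
\]
so $\cE(0)\leq C\ve^2$. Also $\ell\leq C\ve$, and $v$ is exponentially small outside $\Gamma_0(\delta)$. By \eqref{trace}, $\|v(0)\|_*\leq C\ve$. Now apply Theorem \ref{main}.

(2) The mean curvature of a closed hypersurface in $\mathbb R^N$ does not vanish identically. Hence $\bar\mu\not\equiv0$, and there is $\phi\in C_c^\infty(\Omega\times(0,T))$, supported away from the interface, with $\iint\bar\mu\phi\neq0$. On the support of $\phi$ we have $f(u)\leq C\ve\er$, by \eqref{erel} and \eqref{gauss}. Let $I_\ve=\int_0^T\cE\,dt$. Since $|f'|\leq4(\sqrt f+f)$,
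\[
\Big|\iint\mu\phi\Big|=\Big|\iint\big(-\ve u\Delta\phi+\ve^{-1}f'(u)\phi\big)\Big|\leq C\big(\ve+(I_\ve/\ve)^{1/2}+I_\ve\big).
\]
By \eqref{c1}, the left-hand side has a positive limit. So $I_\ve/\ve$ cannot tend to zero along any sequence $\ve\to0$.
\end{proof}

\section{Construction of an adapted distance function}

It remains to prove Proposition \ref{dist}. We first study \eqref{idea} on a single normal line, and then choose $H$.

\subsection{Estimates on a normal line}

Fix a smooth, odd, nondecreasing function $\Theta$ such that $\Theta'$ is supported in $\{1\leq|z|\leq2\}$ and $\int_0^\infty\Theta'(z)z^{-1}dz=1$. Thus $\Theta=0$ on $[-1,1]$. A change of variables and an integration by parts give
\begin{equation}\label{reproduce}
\int_0^\infty\Theta(r/\tau)\,d\tau=r\int_0^\infty\Theta(z)z^{-2}dz=r\qquad(r\in\mathbb R).
\end{equation}

\begin{Lemma}\label{line}
Let $H\in C^1([0,\infty))$ be bounded. Suppose that $H'=F_1+F_2$ and $\int_0^\infty(|F_1|+F_2^2)\,d\tau\leq q$, where $0<q<\infty$. Define
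\[
z(r,\tau)=\frac{r-H(\tau)}\tau,\qquad U(r)=\int_0^\infty\Theta(z)\,d\tau,\qquad
\cK F(r)=\int_0^\infty1_{\{|z|\leq2\}}|F(\tau)|\frac{d\tau}\tau .
\]
Then the following hold, with $C$ depending only on $\Theta$:
\begin{enumerate}
\item $|U(r)-r|\leq\sup|H|$;
\item $\sgn U(r)=\sgn(r-H(0))$ whenever $|r-H(0)|>q$;
\item $\|\cK F\|_{L^2(\mathbb R)}\leq4\|F\|_{L^2(0,\infty)}$;
\item $U\in H^1_{\mathrm{loc}}(\mathbb R)$ and $\|U'-1\|^2_{L^2(\mathbb R)}\leq Cq$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The integrand defining $U$ is bounded, and it vanishes for $\tau\geq|r|+\sup|H|$. Claim (1) follows from \eqref{reproduce} and the monotonicity of $\Theta$.

(2) Since $|F_2|\leq F_2^2+\frac14$, we have $|H(\tau)-H(0)|\leq q+\tau/4$. If $r-H(0)>q$, then $z>-\frac14$ for all $\tau$, and $z\to+\infty$ as $\tau\to0$. So $\Theta(z)\geq0$, with strict inequality for small $\tau$, and $U(r)>0$. The other case is symmetric.

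(3) For fixed $\tau$, the set $\{r:|z|\leq2\}$ is an interval of length $4\tau$. Two such intervals, for $\tau'<\tau$, meet in a set of length at most $4\tau'$, whatever their centers. Hence
\[
\|\cK F\|_{L^2(\mathbb R)}^2\leq8\int_0^\infty|F(\tau)|\,\frac1\tau\int_0^\tau|F(\tau')|\,d\tau'\,d\tau\leq16\|F\|^2_{L^2(0,\infty)}
\]
by Hardy's inequality.

(4) The functions $\int_{1/n}^\infty\Theta(z)\,d\tau$ converge uniformly to $U$. On a bounded interval, their derivatives are dominated by $C\cK1_{(0,\tau_1)}$ for some $\tau_1$, and this function is in $L^2$ by (3). Thus $U\in H^1_{\mathrm{loc}}$ and
\[
U'(r)=\int_0^\infty\Theta'(z)\frac{d\tau}\tau .
\]
Let $\Lambda(z)=\int_0^z\Theta'(z')\,dz'/z'$. This function is even, takes values in $[0,1]$, and equals $0$ for $|z|\leq1$ and $1$ for $|z|\geq2$. Since $\partial_\tau z=-(z+H')/\tau$,
\[
\frac{\Theta'(z)}\tau=-\partial_\tau\big(\Lambda(z)\big)-\frac{\Lambda'(z)H'}\tau .
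\]
We use this identity for $\tau>q$ and obtain
\[
U'(r)-1=\int_0^q\Theta'(z)\frac{d\tau}\tau+\big(\Lambda(z(r,q))-1\big)-\int_q^\infty\Lambda'(z)(F_1+F_2)\frac{d\tau}\tau .
\]
Therefore
\[
|U'-1|\leq C\cK1_{(0,q)}+1_{\{|r-H(q)|\leq2q\}}+C\cK F_2+C\cK(F_11_{(q,\infty)}).
\]
The first three terms have $L^2$ norm at most $C\sqrt q$, by (3) for the first and the third. For the last one, Minkowski's inequality gives
\[
\|\cK(F_11_{(q,\infty)})\|_{L^2(\mathbb R)}\leq\int_q^\infty2\tau^{-1/2}|F_1|\,d\tau\leq2\sqrt q .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{dist}}

For $\tau\geq0$ set
\[
H(\cdot,\tau,t)=\zeta(\tau)\,\cP_{\tau+\ve}h(\cdot,t),
\]
which vanishes for $\tau\geq\delta$. Define $\tilde d$ by \eqref{idea}.

\underline{Step 1.} \emph{Regularity, and the derivatives in $y$ and $t$.} For fixed $\ve$, Lemma \ref{height}(1) and the smoothing property of $\cP_\ve$ show that $H\in H^1(0,T;H^j(\Sigma\times(0,1)))$ for every $j$. So $\tilde d$ is continuous. As in the proof of Lemma \ref{line}(4), we may truncate the integral at $\tau=1/n$, differentiate, and pass to the limit using Lemma \ref{line}(3). This shows that $\tilde d\in H^1(\Sigma\times(-\delta,\delta)\times(0,T))$, and that on each normal line
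\[
|\nabla_y\tilde d|\leq C\cK(|\nabla_yH|),\qquad|D_t\tilde d|\leq C\cK(H_t).
\]
The bound in Lemma \ref{line}(3) does not depend on $H$. Hence, by \eqref{P2},
\begin{align*}
\int_\Sigma\int|\nabla_y\tilde d|^2dr\,dy&\leq C\int_0^1\|\cP_{\tau+\ve}h\|^2_{H^1(\Sigma)}d\tau\leq C|h|_2^2\leq CL,\\
\int_\Sigma\int|D_t\tilde d|^2dr\,dy&\leq C\int_0^1|\cP_{\tau+\ve}h_t|_2^2\,d\tau\leq C\|h_t\|^2_{H^{-1}(\Sigma)}\leq C\|\dot u\|_*^2 .
\end{align*}
The second line is \eqref{d3}. Lemma \ref{line}(1) and \eqref{P3} give $|h^*|_2\leq C|h|_2\leq C|\ell|_2$, which proves \eqref{d1}.

\underline{Step 2.} \emph{The derivative in $r$.} Let $M\leq1$. With $Y_1,Y_2$ from Lemma \ref{height}(2), we have $\partial_\tau H=F_1+F_2$, where
\begin{align*}
F_1&=\zeta(\tau)\,\cP_{\tau+\ve}\dv_\Sigma Y_1,\\
F_2&=\zeta'(\tau)\,\cP_{\tau+\ve}h+\zeta(\tau)\,\cP_{\tau+\ve}\dv_\Sigma Y_2+\zeta(\tau)\,\cP_\tau\Delta_\Sigma\cP_\ve(h-h_0).
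\end{align*}
By \eqref{P1},
\[
\int_0^\infty|F_1|_1\,d\tau\leq C|Y_1|_1\int_0^1\tau^{-1/2}d\tau\leq CM .
\]
By \eqref{P2}, \eqref{hh} and Lemma \ref{basic},
\[
\|\Delta_\Sigma\cP_\ve(h-h_0)\|^2_{H^{-1}(\Sigma)}\leq\|\cP_\ve(h-h_0)\|^2_{H^1(\Sigma)}\leq C\ve^{-1}|k|_2^2\leq CM .
\]
This estimate is the reason for the shift by $\ve$ in the definition of $H$. Using \eqref{P2} once more, and Lemma \ref{interp}, we obtain
\[
\int_0^\infty|F_2|_2^2\,d\tau\leq C(|h|_2^2+|Y_2|_2^2+M)\leq CM .
\]
Thus $q(y)=\ve+\int_0^\infty(|F_1|+F_2^2)\,d\tau$ satisfies $|q|_1\leq CM$, and Lemma \ref{line}(4) gives
\[
\int_\Sigma\int|\partial_r\tilde d-1|^2dr\,dy\leq CM .
\]
Together with Step 1, this bounds the gradient term in \eqref{d2}.

\underline{Step 3.} \emph{The sign of $\tilde d$.} Lemma \ref{height}(2) implies $|\nabla_\Sigma h_0|_1\leq C\sqrt M$. By \eqref{P1} and \eqref{hh},
\begin{equation}\label{shift}
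|\cP_\ve h-h|_1\leq2|h-h_0|_1+\int_0^\ve|\cP_\tau\dv_\Sigma\nabla_\Sigma h_0|_1\,d\tau\leq C\beta .
\end{equation}
If $\omega(y)<1$, we combine Lemma \ref{height}(3) with Lemma \ref{line}(2), where $H(0)=\cP_\ve h$. This gives
\[
\int|u-\tilde u|^2dr\leq C\big(k+|r_0-\cP_\ve h|+q\big)\leq C\big(k+h^2+|h-\cP_\ve h|+q\big).
\]
If $\omega(y)\geq1$, the inequality $|u-\tilde u|^2\leq2|u^2-1|+4$ gives
\[
\int|u-\tilde u|^2dr\leq C(k+\omega).
\]
By Lemmas \ref{basic} and \ref{interp}, Step 2 and \eqref{shift}, each term on the right of these two estimates has integral at most $CM$ over $\Sigma$. This completes the proof of \eqref{d2}, and of Proposition \ref{dist}. \qed

\section{Appendix}

We justify here the chain rule \eqref{chain} and the semigroup estimates \eqref{P1}--\eqref{P3}.

\subsection{The chain rule}

We use the following result \cite[Lemme 3.3]{Br}. Let $\Psi$ be a proper, convex, lower semicontinuous function on a Hilbert space $\mathcal X$. Suppose that $u\in H^1(0,T;\mathcal X)$, $g\in L^2(0,T;\mathcal X')$, and $g(t)\in\partial\Psi(u(t))$ for almost every $t$. Then $\Psi(u)$ is absolutely continuous on $[0,T]$, with derivative $\langle u_t,g\rangle$.

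Take $\mathcal X=(H^1)'$, and let
\[
\Psi(u)=E_\ve(u)+\frac2\ve\|u\|^2=\io\Big(\frac\ve2|\nabla u|^2+\frac{u^4+1}\ve\Big)
\]
on $H^1\cap L^4$, with $\Psi=+\infty$ elsewhere. For a solution of \eqref{model}, the function $g=\mu+4u/\ve\in L^2(0,T;H^1)$ is a subgradient. Subtracting $\frac2\ve\frac d{dt}\|u\|^2=\frac4\ve\langle u_t,u\rangle$ gives \eqref{chain}.

Moreover $u,\sigma\in C([0,T];L^2)$, and $u$ is bounded in $L^4$. Hence $u\in C([0,T];L^3)$ and $\psi(u)\in C([0,T];L^1)$. It follows that $\cE=E_\ve(u)+\io\psi(u)\dv\xi$ and $M$ are continuous.

\subsection{The heat semigroup}

The semigroup $\cP_\tau$ is symmetric and Markovian, so it is a contraction on every $L^p(\Sigma)$. Estimate \eqref{P2} follows by expanding in eigenfunctions of $\Delta_\Sigma$, and it implies the second estimate in \eqref{P1} for $p=2$. For $p=1$, that estimate is dual to
\[
|\nabla_\Sigma\cP_\tau\phi|_\infty\leq C\tau^{-1/2}|\phi|_\infty,\qquad0<\tau\leq2 .
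\]
This bound holds on every closed manifold, since the Ricci curvature is bounded below; see \cite[Section 4.7]{BGL}. Estimate \eqref{P3} is Stein's maximal theorem for symmetric Markov semigroups \cite[Chapter III]{St}.

\end{document}
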